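\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{Ex}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\ns}[1]{{}^*\!#1}

\begin{document}
\title{Integration in quasianalytic Carleman classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a family of sets be described by functions from a quasianalytic Carleman class. We prove that its volume, as a function of the parameters, is definable in an o-minimal structure. To this end we construct a non-homogeneous class with logarithmic singularities, show that it is stable under integration with parameters, and show that it generates an o-minimal structure. For analytic data the result on volumes is due to Comte, Lion and Rolin; their formula fails in every larger class considered here.
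\end{abstract}
\maketitle

\section{Introduction}

This paper is about integrals with parameters, $I(t)=\int f(t,x)\,dx$, in which the integrand and the domain are described by functions from a quasianalytic Carleman class (see Definition~\ref{def:M}). The basic example is the volume of a set depending on parameters. One would like to know that such integrals do not oscillate, that the number of their isolated zeros is bounded uniformly in any further parameters and, above all, that they are definable in an o-minimal structure.

For analytic data this is known. By \cite{LR,CLR}, the volume of a globally subanalytic family is a polynomial in subanalytic functions and their logarithms, and by \cite{CM} such polynomials are stable under integration. For the corresponding question in other o-minimal structures, see \cite{Kai,CCRS}. Much of subanalytic geometry has been carried over to quasianalytic classes \cite{RSW,BM,RS,BBB,BB}, but to our knowledge integration has not. Theorems~\ref{thm:1} and~\ref{thm:2} below do this, under the usual assumptions on the class.

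\begin{definition}\label{def:M}
Let $M_n=n!\,m_n$, where $m_n=\mu_1\cdots\mu_n$ and
\begin{equation}\label{eq:M}
1\le\mu_1\le\mu_2\le\cdots\to\infty,\qquad \sup_n\mu_n^{1/n}<\infty,\qquad \sum_n\frac1{n\mu_n}=\infty .
\end{equation}
A smooth function on an open set is of \emph{class $C^M$} if on each compact subset $|\partial^\beta f|\le C^{|\beta|+1}M_{|\beta|}$ for some $C$ and all $\beta$. The structure $\R_M$ is the real field expanded by the restrictions to closed cubes of functions that are $C^M$ near these cubes. Unless another structure is named, \emph{definable} means definable in $\R_M$.
\end{definition}

The last condition in \eqref{eq:M} is the Denjoy--Carleman condition for quasianalyticity, and $\mu_n\to\infty$ only excludes the analytic class. A typical example is $\mu_n=\log(n+2)$. The class $C^M$ is stable under differentiation, composition and implicit functions, and admits resolution of singularities \cite{BM}. By \cite{RSW} (see also \cite{RS}), $\R_M$ is o-minimal and has the following properties.
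\begin{itemize}
\item[(P1)] A bounded definable set $X$ is a finite union of images of open cubes, of dimension at most $\dim X$, under maps that are $C^M$ near the closed cubes.
\item[(P2)] A nonzero definable germ at $0^+$ has the form $t^{j/q}U(t^{1/q})$, with integers $j,q$, with $U$ of class $C^M$ near $0$, and with $U(0)\neq0$.
\end{itemize}

The difficulty is already visible in the integral
\begin{equation}\label{eq:V}
V(t)=\int_t^1 f(x,t/x)\,\frac{dx}x,\qquad f\in C^M(\R^2),
\end{equation}
which has an asymptotic expansion $\hat A(t)\log t+\hat B(t)$. If $f$ is analytic, both series converge. In general, $\hat A$ need not be the Taylor series of a function in any quasianalytic class (Example~\ref{ex:1}), so $V$ has to be treated as a single object. The proofs of o-minimality in \cite{RSW,KRS,RS} require expansions without logarithms and do not apply. Nor can one rely on Noetherianity of the local rings, which can fail \cite{BK}.

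Our starting point is the work of Buhovsky, Kiro and Sodin \cite{BKS}. They showed that a smooth solution of $g(x^k)=f(x)$, $f\in C^M$, satisfies the non-homogeneous bounds $|g^{(n)}(x)|\le C^{n+1}M_n|x|^{-(1-1/k)n}$, and that these bounds force quasianalyticity even when the best homogeneous bounds do not. We describe integrals in the same spirit, by a class whose estimates degenerate at the boundary (Definition~\ref{def:B}). As in \cite{BKS}, quasianalyticity is then reduced to the classical Denjoy--Carleman theorem.

\medskip
Several other ideas are borrowed. The decomposition of a function into holomorphic pieces goes back to Dyn'kin \cite{Dyn}, and the integration of prepared functions one variable at a time follows \cite{LR,CM}. The use of convex valuations and their coefficient fields to prove finiteness comes from \cite{W96,DL}. The passage from finiteness to uniform finiteness is due to Lion \cite{Lion}.

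\section{Results}

Put $h(r)=\inf_{n\ge0}m_nr^n$. For $b>0$ and $0<r\le1$ consider, on the Riemann surface of the logarithm, the domain
\[
S_r=\{x:\ |x|<b+r,\ \ |x|\min(1,|\arg x|)<r\}.
\]
It consists of the whole logarithmic disc $|x|<r$ and a thin neighbourhood of $(0,b]$. For an integer $p\ge0$, let $H_r^p$ be the space of holomorphic functions $F$ on $S_r^d$ such that
\[
\|F\|_r=\sup|F(x)|\prod_j(1+|\log x_j|)^{-p}<\infty,
\]
and such that, for each $j$, in the region $|x_j|<r$ the function $F$ is a polynomial of degree at most $p$ in $\log x_j$ with coefficients single-valued in $x_j$.

\begin{definition}\label{def:B}
A real function $F$ on $(0,b]^d$ is \emph{basic} if, for some $p$ and $C$,
\[
F=\sum_rF_r,\qquad F_r\in H^p_r,\qquad \|F_r\|_r\le Ch(Cr),
\]
where $r$ runs over all sufficiently small powers of $1/2$. The class $\B_d$ consists of the functions on $(0,\infty)^d$ that are basic on every $(0,b]^d$.
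\end{definition}

\begin{definition}\label{def:C}
A function on $\R^n$ is \emph{$M$-constructible} if it is a finite sum of functions $g\cdot F(\phi_1,\dots,\phi_d)$, where $g$ is definable, the $\phi_j$ are definable, positive and bounded, and $F\in\B_d$.
\end{definition}

These functions form an algebra, which contains all definable functions and the logarithms of the positive ones.

\begin{theorem}\label{thm:1}
Let $f$ be $M$-constructible on $\R^n\times\R^k$. There is an $M$-constructible function $I$ on $\R^n$ such that $I(t)=\int_{\R^k}f(t,x)\,dx$ whenever the integral converges absolutely.
\end{theorem}

In one variable, the new class has an explicit quasianalytic property.

\begin{prop}\label{prop:one}
An $M$-constructible function on $\R$ has, as $t\to0^+$, an asymptotic expansion $\sum_{j\ge j_0}t^{j/q}P_j(\log t)$, with polynomials $P_j$ of bounded degree. If all the $P_j$ are zero, then the function vanishes for small $t>0$.
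\end{prop}

The next theorem is the main result.

\begin{theorem}\label{thm:2}
The expansion of the real field by all $M$-constructible functions is o-minimal.
\end{theorem}

In particular, \emph{a single o-minimal structure defines the volumes of all families definable in $\R_M$}, together with the sets of parameters where these volumes are finite. Indeed, $\operatorname{vol}X_t=\sup_N\operatorname{vol}(X_t\cap\{|x|<N\})$.

We end with two examples. The first shows that new functions are unavoidable, and the second is an application.

\begin{Ex}\label{ex:1}
Let $\varphi(x)=\sum_rh(r)\,r^2/(r^2+x^2)$, where $r=1,\frac12,\frac14,\dots$ This positive function is of class $C^M$ by \eqref{eq:h} below. Its Taylor coefficients at $0$ satisfy $|c_{2j}|\ge h(r)r^{-2j}$ for every $r$, so its Taylor series diverges. Take $f(x,y)=\varphi(x)\varphi(y)$ in \eqref{eq:V}. Then $V(t)$ is the area of a definable family, and Taylor's formula shows that the coefficient of $t^j\log(1/t)$ in its expansion is $c_j^2$.

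Suppose that $V$ is a polynomial in functions definable in $\R_N$ and their logarithms, for some sequence $N$ as in Definition~\ref{def:M}. By (P2), near $0$ we then have $V=\sum A_i(t)\log^it$ with $A_i$ definable in $\R_N$, and for some $q$ the germ $-A_1(s^q)$ is of class $C^N$ with Taylor series $\sum c_j^2s^{qj}$. This contradicts Bang's theorem \cite{Bang}: in a quasianalytic class, a Taylor series with nonnegative coefficients converges.
\end{Ex}

\begin{Ex}
Let $H,P,Q$ be functions of $(x,y,\lambda)$ of class $C^M$ near a closed cube. For fixed $\lambda$, consider the Abelian integral $\oint P\,dx+Q\,dy$ as a function of a regular oval of $H(\cdot,\cdot,\lambda)$ in the open square. The ovals and their interiors form definable families. By Green's formula and Theorems~\ref{thm:1} and~\ref{thm:2}, the number of isolated zeros of the integral is bounded independently of $\lambda$. This extends the theorem of Varchenko and Khovanskii \cite{Var,Kho} to quasianalytic classes.
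\end{Ex}

\section{Theorem \ref{thm:1} and Proposition \ref{prop:one}}

The letters $C,c$ denote positive constants which may change from one occurrence to the next. By \eqref{eq:M}, $m_{n+K}\le C^{n+1}m_n$ for each fixed $K$. Hence, for $r\le1$ and with a dyadic sum,
\begin{equation}\label{eq:h}
r^{-K}h(r)\le Ch(Cr),\qquad \sum_rr^{-n}h(Cr)\le C^{n+1}m_n .
\end{equation}
We write $F^r=\sum_{r'\ge r}F_{r'}$; these partial sums are bounded in norm. Conversely, by \eqref{eq:h}, a function is basic as soon as it is a limit of functions $F^r\in H^p_{cr}$ with $\|F^r-F^{2r}\|_{cr}\le Cr^{-C}h(Cr)$.

\begin{lemma}\label{lem:ops}
\textup{(a)} The basic functions on $(0,b]^d$ form an algebra, stable under $\theta_j=x_j\partial_{x_j}$. It contains $\log x_j$ and all functions that are $C^M$ near $[0,b]^d$. The elements of $\B_d$ are of class $C^M$ on $(0,\infty)^d$.

\textup{(b)} Let $F$ be basic on $(0,b']^e$, and let $\phi_i=x^{\alpha_i}U_i(x)$, $1\le i\le e$, where $\alpha_i\in\mathbb Z_+^d$ and $U_i$ is positive and $C^M$ near $[0,b]^d$. If $\phi_i<b'$ on $[0,b]^d$, then $F\circ\phi$ is basic on $(0,b]^d$.

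\textup{(c)} Let $F$ be basic on $(0,b]^{d+2}$, $b>1$, and let $q\in\mathbb Z$. Then
\[
I(y,\sigma)=\sigma^{3|q|}\int_{\sigma^2}^1F(y,\tau,\sigma^2/\tau)\,\tau^q\,\frac{d\tau}\tau
\]
is basic on $(0,\sqrt b]^{d+1}$.
\end{lemma}

\begin{proof}
(a) For products, multiply the partial sums. The statements on $\theta_j$ and on $\B_d$ follow from Cauchy's estimates and \eqref{eq:h}. A function $f$ that is $C^M$ near a cube $K$ has a smooth extension $\tilde f$ to $\mathbb C^d$ with $|\bar\partial\tilde f|\le Ch(C\operatorname{dist}(\cdot,K))$; see \cite{Dyn,FNRS}. Solving $\bar\partial u=\bar\partial\tilde f$ with H\"ormander's estimate on a convex $Cr$-neighbourhood of $K$ gives a holomorphic function $f^r=\tilde f-u$ with $|f^r-\tilde f|\le Cr^{-C}h(Cr)$ on a neighbourhood of half the size. So $f$ is basic.

(b) Take the approximants $U_i^r$ just constructed, symmetrized so as to be real on $\R^d$, and put $\phi^r_i=x^{\alpha_i}U_i^r$. By \eqref{eq:h} the $U_i^r$ are uniformly Lipschitz, so $|\arg U_i^r|\le Cr$ on $S_r^d$. The function $\omega(x)=|x|\min(1,|\arg x|)$ satisfies $\omega(xy)\le|y|\omega(x)+|x|\omega(y)$. Hence, for small $r$, the map $\phi^r$ sends $S_r^d$ into the domain $S_{Cr}^e$ associated with $b'$. Moreover, $|\phi_i^r|<Cr$ when $|x_j|<r$ and $\alpha_{ij}>0$. Thus $F^{2Cr}\circ\phi^r\in H_r^{ep}$, where $C$ is taken to be a power of $2$. By Cauchy's estimates, consecutive terms of this sequence differ by at most $Cr^{-C}h(Cr)$ in norm.

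(c) Split the integral at $\tau=\sigma$, and replace $\tau$ by $\sigma^2/\tau$ in the lower part. It then suffices to treat $\sigma^{|q|}\int_\sigma^1$, and we do so for each $F_r$. For $\sigma\in S_{cr}$, integrate along the real segment from $1$ to $|\sigma|$ and then along the circular arc to $\sigma$. Both $\tau$ and $\sigma^2/\tau$ stay in $S_r$. The result is holomorphic and is bounded by $C\|F_r\|_r(1+|\log\sigma|)^{2p+1}$, times the logarithmic weight in $y$.

Now let $|\sigma|<cr$. For $r/2\le\tau\le1$ we have $|\sigma^2/\tau|<r$, so the integrand is a polynomial in $\log\sigma$ with single-valued coefficients. On the rest of the path both variables have modulus at most $r/2$. There the integrand is a convergent series in the terms $\tau^i\sigma^{2j}\log^k\tau\log^l\sigma$, $k+l\le2p$, which can be integrated term by term. Thus the integral belongs to $H^{2p+1}_{cr}$, with norm at most $C\|F_r\|_r$.
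\end{proof}

Apply (b) with $\phi_j=bx_j/(1+x_j)$. It shows that if $F$ is basic on $(0,b]^d$, then
\begin{equation}\label{eq:glob}
F(x)=F_1\Big(\frac{x_1}{b-x_1},\dots,\frac{x_d}{b-x_d}\Big)\quad\text{on }(0,b)^d,\qquad F_1\in\B_d.
\end{equation}
So in Definition~\ref{def:C} we may also use functions basic on $(0,b]^d$, $b>1$, provided that $\phi_j\le1$.

\begin{lemma}\label{lem:est}
Let $F$ be basic on $(0,b]^d$.

\textup{(a)} For $|\beta|\le n$ and $x\in(0,b]^d$,
\[
|\partial^\beta F(x)|\le C^{|\beta|+1}\beta!\prod_j(1+|\log x_j|)^p\max(\mu_n,1/x_j)^{\beta_j}.
\]

\textup{(b)} Fix $I\subset\{1,\dots,d\}$. Substitute $x_j=\pi_jt_j(1+w_j)$ and $\lambda_j=\log t_j$ for $j\in I$, and $x_j=\pi_j(1+w_j)$, $\pi_j\le b$, for $j\notin I$. There is a formal series $\hat F=\sum_\nu F_\nu\,(t,w)^\nu$ with the following properties. Each $F_\nu$ is a polynomial in $\lambda_j,\pi_j,\log\pi_j$ \textup{($j\in I$)} whose coefficients are basic functions of $(\pi_j)_{j\notin I}$. If $R\ge2$ bounds all $\pi_j^{\pm1}$ and $\Lambda=(R+|\lambda|)^C$, then
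\[
|F_\nu|\le\Lambda(CR)^{|\nu|}m_{|\nu|},\qquad |F(x)-F^{[n]}(t,w)|\le\Lambda(CR)^nm_n|(t,w)|^n
\]
for $x\in(0,b]^d$ and $|w|\le\frac12$. Here $F^{[n]}$ is the sum of the terms of degree less than $n$. The map $F\mapsto\hat F$ is a ring homomorphism, and it takes $\theta_j$ to $(1+w_j)\partial_{w_j}$.
\end{lemma}

\begin{proof}
(a) Apply Cauchy's estimates to $F_r$ with radii $c\min(r,x_j)$. Then use
\[
\max(1/r,1/x_j)\le\max(1,1/(r\mu_n))\max(\mu_n,1/x_j),
\]
and sum over $r$ by means of \eqref{eq:h} and $m_{|\beta|}\le\mu_n^{|\beta|}$.

(b) Where $|x_j|<r$ for all $j\in I$, the function $F_r$ is a polynomial in the $\log x_j$, $j\in I$. Its coefficients are finite combinations of rotations of $F_r$, multiplied by powers of these logarithms. They therefore extend holomorphically to $x_j=0$. For $|x_j|\le r/2$ they have norm at most $Cr^{-1}\|F_r\|_r$ as functions of the other variables. By \eqref{eq:h}, each of their Taylor coefficients in $(x_j)_{j\in I}$, summed over $r$, is basic in the other variables.

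Now make the substitution, writing $\log x_j=\log\pi_j+\lambda_j+\log(1+w_j)$ and treating $\lambda$ as a constant. We obtain a function of $(t,w)$ that is holomorphic, and bounded by $\Lambda r^{-1}h(Cr)$, on a polydisc of radius $cr/R$. Its Taylor coefficients of degree $n$ are at most $\Lambda r^{-1}h(Cr)(CR/r)^n$. Its remainder of order $n$ is at most the same quantity times $|(t,w)|^n$ on the polydisc of half the radius. Outside that polydisc the same bound follows by estimating $F_r(x)$ and the Taylor terms separately. Sum over $r$. The last assertion holds for the partial sums $F^r$ and passes to the limit.
\end{proof}

By uniqueness of asymptotic expansions, $\hat F$ depends neither on $b$ nor on the decomposition of $F$. The next lemma is our form of the reduction used in \cite{BKS}.

\begin{lemma}\label{lem:flat}
Let $G\in C^\infty(0,s_0)$, and let $0<\rho(s)\le s/2$ and $|\rho'|\le1/2$. If
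\[
|G|\le Ch(C\rho),\qquad |G^{(n)}|\le C^{n+1}n!\,\rho^{-1}\max(\mu_n,1/\rho)^n\quad(n\ge1),
\]
then $G\equiv0$.
\end{lemma}

\begin{proof}
On $[s-\rho(s),s]$ the function $\rho$ is comparable to $\rho(s)$. Gorny's inequality \cite{Gor} for the sup norms on this interval gives
\[
\|G^{(n)}\|^2\le C^n\|G\|\max\big(\|G^{(2n)}\|,\ (2n)!\,\rho^{-2n}\|G\|\big).
\]
Since $\rho^{-2n-1}h(C\rho)\le C^nm_{2n}\le C^n\mu_{2n}^{2n}$, we get $|G^{(n)}|\le(Cn\mu_{2n})^n$ on $(0,s_0)$. Also $G=O(s^N)$ for every $N$, so $G$ is flat at $0$. As $\sum1/(n\mu_{2n})=\infty$, the Denjoy--Carleman theorem gives $G\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
Let $f$ be the given function. By (P2) and Lemma~\ref{lem:ops}, we have $f(s^q)=s^{-k}F(s)$ for small $s$, with $F$ basic. Lemma~\ref{lem:est}(b) gives the expansion. If it is zero, the same lemma and \eqref{eq:h} give $|F(s)|\le Ch(Cs)$. By Lemma~\ref{lem:est}(a), Lemma~\ref{lem:flat} applies with $\rho=s/2$.
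\end{proof}

We shall use the monomialization theorem of Belotto da Silva and Bierstone \cite[Theorem~1.11]{BB}. Let $\Psi$ be a $C^M$ map to $\R^n$ from a manifold with a simple normal crossings divisor $D$. Then each compact set is covered by the images of finitely many compact sets under compositions $\sigma$ of local blowings-up and power substitutions, such that $\Psi\circ\sigma$ factors through a \emph{monomial} map $\Psi'$ to an $n$-dimensional manifold. This means that locally there are $C^M$ coordinates $(u,v,w)$, with $\sigma^{-1}(D)\subset\{\prod u_i=0\}$, in which the components of $\Psi'$ have the forms
\[
u^{\alpha_j},\qquad u^{\beta_i}(c_i+v_i),\qquad v_l,\qquad 0 .
\]
Each $v$-variable occurs in exactly one component, and the $\beta_i$ lie in the rational span of the $\alpha_j$. If the source has dimension $n+1$, there is either a $w$-variable or a nonzero integer vector orthogonal to all the $\alpha_j$. In both cases, in the coordinates $\xi=(u,v,w)$, the map $\Psi\circ\sigma$ is constant along the curves $\tau\mapsto(\tau^{\kappa_j}\xi_j)_j$, for some $\kappa\in\mathbb Z^{n+1}\setminus\{0\}$.

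\begin{proof}[Proof of Theorem \ref{thm:1}]
By Fubini's theorem we may assume $k=1$. By induction on $n$ we may ignore a definable set of parameters $t$ of dimension less than $n$. Hence we may also ignore definable subsets of $\R^{n+1}$ of dimension at most $n$. Partition $\R^{n+1}$ and replace large coordinates by their reciprocals. We are reduced to integrating, over the fibres of a bounded definable set $A$, a sum of terms $\pm\psi_i^{\pm1}F(\psi)$. Here $\psi$ is a tuple of positive bounded definable functions on $A$, and each $F$ belongs to some $\B_d$.

Apply (P1) to the graph of $\psi$, resolve the singularities of the $\psi_i$, and monomialize the map $t$. Cut the resulting coordinate cubes into orthants. Up to a set of smaller dimension, the graph is then covered by the images of $(0,1)^{n+1}$ under finitely many maps $\sigma$, each $C^M$ near $[0,1]^{n+1}$, with two properties. Every $\psi_i\circ\sigma$ is a monomial times a positive unit, and $t\circ\sigma$ is constant along the curves $\tau^\kappa\xi$, where we may assume that some $\kappa_j$ is positive.

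By definable choice and cell decomposition, we may assume that $A$ is an open cell and that $\sigma(\xi(t,x))=(t,x,\psi(t,x))$ for one such $\sigma$ and a definable $C^1$ map $\xi$. The differential of $t\circ\sigma$ has rank $n$ at $\xi(t,x)$. Hence each fibre $A_t$ is mapped onto an arc
\[
\xi_j=c_j(t)\tau^{\kappa_j},\qquad \varepsilon(t)<\tau<1,
\]
with definable functions $c_j\in(0,1]$ and $\varepsilon\ge0$. On this arc $dx=\sum\kappa_j\theta_j(x\circ\sigma)\,d\tau/\tau$. By Lemma~\ref{lem:ops}, the integral over $A_t$ equals
\[
\int_{\varepsilon}^1\xi^{-\alpha}F(\xi)\,\frac{d\tau}\tau=c^{-\alpha}\int_\varepsilon^1F(\xi)\,\tau^q\,\frac{d\tau}\tau ,
\]
for some $\alpha\in\mathbb Z_+^{n+1}$, some $q\in\mathbb Z$, and a new function $F$ that is basic on $(0,b]^{n+1}$, $b>1$.

Where $\varepsilon>0$, write $\xi_j=y_j\tau^{\kappa_j}$ if $\kappa_j\ge0$, and $\xi_j=y_j(\varepsilon/\tau)^{-\kappa_j}$ if $\kappa_j<0$. The functions $y_j(t)$ are definable and take values in $(0,1]$. By Lemma~\ref{lem:ops}(b),(c), the integral equals $c^{-\alpha}\varepsilon^{-3|q|/2}I(y,\sqrt\varepsilon)$, with $I$ basic on a cube of side greater than $1$. By \eqref{eq:glob}, this is $M$-constructible.

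Where $\varepsilon=0$, all $\kappa_j$ are nonnegative. If the integral converges, it is the limit of $c^{-\alpha}s^{-3|q|}I(c,s)$ as $s\to0$. It is therefore $c^{-\alpha}$ times the coefficient of $s^{3|q|}\log^0s$ in the expansion of $I(c,s)$. By Lemma~\ref{lem:est}(b), this coefficient is a basic function of $c$.
\end{proof}

\section{Theorem \ref{thm:2}}

The main point is that a square system built from basic functions has finitely many regular solutions. We deduce this from Proposition~\ref{prop:main}, a statement about nonstandard points. It is proved by expanding in the smallest scale present. The coefficients of the expansion involve fewer logarithmic variables, and Lemma~\ref{lem:van} converts formal identities into true ones.

\subsection{Tame points}
Let $\cR=\B_d[y_1,\dots,y_l]$. Its elements are functions of $u=(x,y)\in(0,\infty)^d\times\R^l$, and we call the $x_j$ the \emph{arguments}. Jacobian minors are formed with $\theta_j$ and $\partial_{y_i}$, so they belong to $\cR$. A \emph{rational function} is a quotient of two elements of $\cR$.

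Given a prime ideal $\p\subset\cR$, choose $g\in\p^k$, with $k$ as large as possible, which has a $k\times k$ Jacobian minor $J_0\notin\p$. For a multiple $J\notin\p$ of $J_0$, the set
\[
Y(g,J)=\{g=0,\ J\ne0\}
\]
is a $C^M$ manifold. Bordering $J_0$ by the differential of a function defines vector fields $D_i$ that form a frame on this manifold. By the maximality of $k$, they map $\p$ into itself. Quasianalyticity now gives:
\begin{equation}\label{eq:star}
\text{if $\p$ vanishes at a point of $Y(g,J)$, it vanishes on the component of that point.}
\end{equation}

Let $\ns\R$ be the ultrapower of $\R$ by a nonprincipal ultrafilter on $\mathbb N$. For internal sets and maps, connectedness and continuity are meant in the internal sense. A \emph{point} is now a tuple $u=(x,y)$ in $\ns\R$ with positive finite arguments. Let $O$ be a convex subring of $\ns\R$, with maximal ideal $\m$. The point $u$ is \emph{$O$-bounded} if all $1/x_j$ and $y_i$ lie in $O$. In this case $f(u)\in O$ for $f\in\cR$, and $u'\equiv u$ implies $f(u')\equiv f(u)$ modulo $\m$. Put
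\[
\p_O(u)=\{f:f(u)\in\m\},\qquad \p(u)=\{f:f(u)=0\}.
\]
An $O$-bounded point is \emph{$O$-exact} if these two prime ideals coincide.

For a positive infinitesimal $z$, let $v(a)\in[-\infty,\infty]$ be the standard part of $\log|a|/\log z$. We shall use the convex rings $O_z=\{v>-\infty\}$ and $O_z^-=\{v\ge0\}$. There is no convex ring strictly between them.

\begin{definition}
A point $u$ is \emph{tame} if for every $J\notin\p(u)$ there is a connected standard set $U$, with $u\in\ns U$, on which $\p(u)$ vanishes and $J$ has no zeros.
\end{definition}

For a tame point, \eqref{eq:star} allows us to take for $U$ a component of a manifold $Y(g,J)$ associated with $\p(u)$. We always include in $J$ the factor $\prod(b-x_j)$, with a standard $b$ exceeding the standard parts of the arguments. We call such a $U$ a \emph{leaf} of $u$, and denote its dimension by $\dim u$. An element of $\cR$ vanishes on $U$ if and only if it vanishes at $u$. The \emph{gauge} of $U$ is the rational function
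\[
R=2+|y|^2+J^{-2}+\sum_j\big(x_j^{-2}+(b-x_j)^{-2}\big).
\]
It is proper on $U$, and every element of $\cR$ is $O(R^C)$ on $U$.

We record the form of Newton's method that we need. It follows by applying the contraction principle to $w\mapsto w-g'(w_0)^{-1}g(w)$.

\begin{lemma}\label{lem:newton}
Let $B\ge4$, and let $g$ be a square $C^2$ or holomorphic system on the ball $|w-w_0|\le B^{-3}$. Suppose that $\|g'(w_0)^{-1}\|\le B$, $\|g''\|\le B$ and $|g(w_0)|\le B^{-5}$. Then $g$ has exactly one zero $w_1$ in the ball, and $|w-w_1|\le2B|g(w)|$ for every $w$ in the ball. This zero is regular and lies in the interior, so it depends continuously, or holomorphically, on parameters.
\end{lemma}

We always apply the lemma by varying only the $k$ variables that occur in $J_0$. Taking $B\in O$ large, and applying it along a segment, we obtain the following.
\begin{itemize}
\item[(N)] Let $u$ be $O$-bounded, with $g(u)\in\m^k$ and $J(u)\notin\m$. Then $u$ is congruent modulo $\m$ to a point of $\ns Y(g,J)$. Any two such points are joined in $\ns Y(g,J)$ by an internal path of points congruent to $u$.
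\end{itemize}

\begin{lemma}\label{lem:ext}
\textup{(a)} If $u$ is tame, then so is $(u,\eta)$ for every $\eta\in\ns\R$.

\textup{(b)} If $u$ is $O$-exact, there is a real closed field $E\subset O$ that contains all the values $f(u)$, $f\in\cR$, and satisfies $O=E+\m$. For $\eta\in E$, the point $(u,\eta)$ is $O$-exact.
\end{lemma}

\begin{proof}
(a) Let $\p=\p(u)$, let $K$ be the fraction field of $\cR/\p$, and let $J\in\cR[Y]$ satisfy $J(u,\eta)\ne0$. If $\eta$ is algebraic over $K$, let $Q$ be its minimal polynomial. Otherwise let $Q$ be the square-free part of $J$ over $K$. Clear denominators and lift $Q$ to $\cR[Y]$. Choose a connected standard set $U$, with $u\in\ns U$, on which $\p$ vanishes and the leading coefficient and discriminant of $Q$ do not. We can also arrange that over $U$ the polynomials $J$ and $Q$ have no common roots in the first case, and the same roots in the second. The real roots of $Q$ are continuous functions on $U$.

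In the first case take the graph of the root that passes through $(u,\eta)$; division by $Q$ shows that $\p(u,\eta)$ vanishes on it. In the second case $\p(u,\eta)=\p[Y]$, and we take the band between the roots that contains $(u,\eta)$.

(b) The values $f(u)$ generate a subfield of $O$. A maximal subfield of $O$ containing it is real closed and maps onto $O/\m$ (see \cite{DL}).
\end{proof}

\begin{prop}\label{prop:main}
Every $O$-bounded point is congruent modulo $\m$ to a tame $O$-exact point. In particular \textup{(}take $O=\ns\R$\textup{)}, every point is tame.
\end{prop}

By Lemma~\ref{lem:ext}, for each $d$ it suffices to prove this for $l=0$. We denote the assertion for $x$ and $O$ by $\mathrm A(x,O)$, and we shall verify it as follows. Let $\p=\p_O(x)$, choose $g$ and $J_0$ for $\p$, and use (N) to find $x'\equiv x$ with $g(x')=0$. By \eqref{eq:star}, the point $x'$ is tame and $O$-exact provided that the following holds.
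\begin{itemize}
\item[(C)] For every multiple $J\notin\p$ of $J_0$, the component of $x'$ in $\ns Y(g,J)$ contains a standard point at which $\p$ vanishes.
\end{itemize}

\subsection{Good curves}
Let $L$ be one of the coordinates $y_i$, and put $z=e^{-L}$. A \emph{good curve} is a standard smooth curve $u(s)$, $0<s<s_0$, which is a regular solution of a square system $e(u,s)=0$ over $\cR[s]$, and which has these properties as $s\to0$:
\begin{itemize}
\item $L\to+\infty$;
\item the arguments and their first derivatives in $s$ are bounded;
\item each element of $\cR[s]$ either vanishes identically on the curve or has absolute value $z^{o(1)}$.
\end{itemize}
For example, fixing all other coordinates and putting $L=1/s$ gives a good curve. Implicit differentiation shows that, along a good curve, each derivative of an element of $\cR$ is bounded by $z^{o(1)}$.

\begin{lemma}\label{lem:path}
Assume Proposition~\ref{prop:main} for $d$ arguments. Let $u$ be a point with $d$ arguments, at which $L$ is positive and infinite, and which is $O_z^-$-exact for $z=e^{-L(u)}$. Let $U$ be a leaf of $u$, with gauge $R$. Then there are a good curve in $U$ and a connected internal subset of $\ns U$ which contains both $u$ and a point of the curve with infinitesimal $s$, and on which $(\log R)/L$ is a positive infinitesimal.
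\end{lemma}

\begin{proof}
We use induction on $\dim u$, which is positive because $L(u)$ is infinite.

Let $\dim u=1$. Then $U$ is diffeomorphic to a line, and $u$ lies infinitely far towards one of its ends. If $f\notin\p(u)$, tameness gives a standard interval in $U$ that contains $u$ and on which $f\neq0$. Hence each rational function has, near that end, the same sign as at $u$. The same applies to its derivatives along $U$. In particular, $L\to+\infty$. For $f\notin\p(u)$ and $\eta>0$, the functions $\log|f|\pm\eta L$ have rational derivatives. So they are monotone near the end, and there they have the same signs as at $u$. By exactness, this gives $|f|=z^{o(1)}$. The arguments have limits $\bar x_j$. Among the functions $1/L$ and $|x_j-\bar x_j|$, take for $s$ one whose derivative is largest in absolute value near the end. This gives a good curve through $u$.

Let $\dim u\ge2$. The function $L$ is not constant on $U$. After adding to $R$ the square of a coordinate, if necessary, we may assume that $dL\wedge dR\not\equiv0$ on $U$. Let $u_1$ minimize $R$ on the component of $u$ in the internally compact set
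\[
\{u'\in\ns U:\ L(u')=L(u),\ R(u')\le R(u)\}.
\]
Then $dL\wedge dR=0$ at $u_1$. So some $f\in\cR$ that is not identically zero on $U$ vanishes at $u_1$. Since $R(u_1)\le R(u)\in O_z^-$, the point $u_1$ is $O_z^-$-bounded. It is therefore congruent to a tame $O_z^-$-exact point $u_2$. By (N), $u_1$ and $u_2$ are joined in $\ns U$ by a path on which $L$ and $R$ change only infinitesimally. By exactness, $f(u_2)=0$. Choose a leaf $U_2\subset U$ of $u_2$ whose gauge satisfies $R\le R_2^C$. As $f$ vanishes on $U_2$, quasianalyticity gives $\dim U_2<\dim U$. Apply the induction hypothesis to $u_2$.
\end{proof}

\subsection{Vanishing along good curves}\label{sec:van}
Let $\cR'=\B_{d'}[y]$. Let $U$ be either a leaf for $\cR'$, with gauge $R$, or the product of a leaf and the $L$-axis, in which case we add $L^2$ to the gauge. In both cases $L$ is a coordinate on $U$, and $z=e^{-L}$.

We are given numbers $a_1,\dots,a_d\ge0$, with $I=\{j:a_j>0\}$, and coordinates $\pi_1,\dots,\pi_d$ on $U$. For $j\notin I$, the coordinate $\pi_j$ is an argument. For $j\in I$, it equals $1$, an argument or the reciprocal of an argument on $U$. Substitute
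\begin{equation}\label{eq:sub}
x_j=\pi_jz^{a_j}(1+w_j).
\end{equation}
By Lemma~\ref{lem:est}(b), with $t_j=z^{a_j}$ and $\lambda_j=-a_jL$, every $F\in\B_d$ has a series $\hat F(t,w)$ with coefficients in $\cR'$.

We are also given $g\in\B_d^k$, a multiple $J$ of $J_0=\det(\theta_jg_i)_{i,j\le k}$, a number $0<\delta\le1$ with $\delta\le a_j$ for $j\in I$, and an integer $\kappa\ge1$. Put $N=10(\kappa+2)$. Finally, we are given a finite sum $W(Z)=\sum_{\alpha\ge2\delta}W_\alpha Z^\alpha$, where the $d$ entries of each $W_\alpha$ are coordinates on $U$. Here $Z$ is a new variable, \emph{independent of $L$}, and all our series in $Z$ have finitely many exponents below any bound. We assume that, on $U$,
\begin{equation}\label{eq:hyp}
\operatorname{ord}\hat g(Z^a,W(Z))\ge N,\qquad \operatorname{ord}\hat J(Z^a,W(Z))\le\kappa ,
\end{equation}
and that the reciprocal of the leading coefficient of the second series is $O(R^C)$. The series $\hat J_0(Z^a,W(Z))$ then also has order at most $\kappa$, and the reciprocal of its leading coefficient is also $O(R^C)$.

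Newton's iteration in $w_1,\dots,w_k$ gives a formal solution $\hat w(Z)$ of $\hat g(Z^a,\hat w)=0$, with $\operatorname{ord}(\hat w-W)\ge N-\kappa$. Its coefficients are rational functions, each $O(R^C)$ on $U$.

There is also a true solution on the set $\Omega=\{u\in U:z\le R^{-N_1}\}$, if $N_1$ is large. Indeed, by Lemma~\ref{lem:est}(b), at $w=W(z)$ we have $|g|\le z^{N-1}$ and $|J|\ge z^{\kappa+1/2}$, while the derivatives in $w$ of order at most two are $O(R^C)$. So Lemma~\ref{lem:newton} applies with $B=z^{-\kappa-2}$. It gives a solution $w(u)$ and, through \eqref{eq:sub}, a $C^M$ map
\[
\Phi:\Omega\to Y(g,J).
\]
The truncations of $\hat w(z)$ are approximate solutions of $g=0$. By the estimate in Lemma~\ref{lem:newton}, it follows that
\begin{equation}\label{eq:asym}
w(u)\sim\hat w(z),\qquad F(\Phi(u))\sim\hat F(z^a,\hat w(z)),
\end{equation}
as asymptotic expansions in powers of $z$. This holds along good curves in $U$, and also at nonstandard points where $(\log R)/L$ is a positive infinitesimal.

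\begin{lemma}\label{lem:van}
Let $F\in\B_d$, and suppose that the series $\hat F(Z^a,\hat w(Z))$ is zero on $U$. Then $F\circ\Phi$ vanishes on every good curve in $\Omega$.
\end{lemma}

\begin{proof}
Let $x(s)=\Phi(u(s))$ and $G(s)=F(x(s))$. Since $G$ is of class $C^M$, it suffices to consider small $s$. We verify the hypotheses of Lemma~\ref{lem:flat} with $\rho=z^\epsilon$, for a small fixed $\epsilon>0$. The conditions on $\rho$ hold because $s$ and $L'$ are $z^{o(1)}$.

\emph{Step 1: $|G|\le h(\rho)$.} Fix a small $s$, and let $n$ be the largest integer with $\mu_n\le1/\rho$. Then $h(\rho)=m_n\rho^n$, and $n\to\infty$ as $s\to0$. Freeze $u=u(s)$, including $L$, and let $Z$ vary over the logarithmic disc $|Z|\le z^{1/2}$. By Lemma~\ref{lem:est}(b), the coefficients of $\hat g$ and $\hat F$ of degree $i\le n$ are at most
\[
\rho^{-2i-1}\le|Z|^{-4\epsilon i-2\epsilon}.
\]
The coefficients of $W$, and the reciprocal of the leading coefficient of $\hat J_0(Z^a,W)$, are at most $|Z|^{-\epsilon}$. Let $\epsilon\le\delta/10$. On $|w|\le|Z|^\delta$, the polynomials $g^{[n]}(Z^a,w)$ and $F^{[n]}(Z^a,w)$, and their first two derivatives in $w$, are then $O(|Z|^{-C\epsilon})$. Moreover, after the substitution $w=W(Z)$, their terms of order at least $A$ in $Z$ contribute $O(|Z|^{A-C_A\epsilon})$, for each fixed $A$. All these constants are independent of $n$ and $s$.

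Use this with $A=N$ for $g^{[n]}$. For its Jacobian determinant, use it with $A$ equal to the next possible exponent after the leading one. If $\epsilon$ is small enough, \eqref{eq:hyp} gives
\[
|g^{[n]}(Z^a,W)|\le|Z|^{N-1},\qquad |\det(\partial_{w_j}g_i^{[n]})_{i,j\le k}(Z^a,W)|\ge|Z|^{\kappa+1}.
\]
Lemma~\ref{lem:newton}, with $B=|Z|^{-\kappa-2}$, yields a holomorphic solution $w_n(Z)$ of $g^{[n]}=0$. The function $\psi(Z)=F^{[n]}(Z^a,w_n(Z))$ satisfies $|\psi|\le|Z|^{-1}$.

Let $\tilde w$ be the truncation of $\hat w$ at order $n\delta$. By the hypothesis of the lemma, both $g^{[n]}(Z^a,\tilde w)$ and $F^{[n]}(Z^a,\tilde w)$ are finite sums of powers of $Z$ with exponents at least $n\delta$. The estimate in Lemma~\ref{lem:newton} therefore gives $\psi=O(|Z|^\gamma)$ as $|Z|\to0$, uniformly in $\arg Z$, where $\gamma=n\delta-\kappa-3$. So $Z^{-\gamma}\psi$ is a bounded holomorphic function of $\log Z$ in a half-plane. By the maximum principle,
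\[
|\psi(z)|\le z^{(\gamma-1)/2}.
\]
At $Z=z$ and $w=w(u)$, the polynomials $g^{[n]}$ and $F^{[n]}$ differ from $g$ and $F$ by at most $\rho^{-2n-1}z^{n\delta}\le z^{n\delta/2}$. Hence $|w(u)-w_n(z)|\le2z^{n\delta/2-\kappa-2}$ and $|G(s)-\psi(z)|\le z^{n\delta/2-\kappa-4}$. For small $s$ we conclude that $|G(s)|\le z^{n\delta/3}\le\rho^n\le h(\rho)$.

\emph{Step 2: derivatives of fixed order.} Write $A\lesssim A'$ if, for each $\eta>0$, we have $|A|\le z^{-\eta}A'$ for small $s$. By implicit differentiation, each derivative of $w(u(s))$ and of $J_0(x(s))$ is bounded by a power of $1/z$. Landau's interpolation inequality, applied to the remainders, then shows that their expansions \eqref{eq:asym} can be differentiated term by term. It follows from \eqref{eq:sub} that, for each fixed $i$,
\begin{equation}\label{eq:fixed}
x_j^{(i)}\lesssim x_j,\qquad (J_0\circ x)^{(i)}\lesssim|J_0\circ x|,\qquad |x_j'|\le C .
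\end{equation}
For the last bound, note that $x_j'\to0$ if $j\in I$, and $x_j'=\pi_j'+o(1)$ otherwise. By the definition of a good curve, the same bounds hold for the arguments of $u(s)$ and for the Jacobian of $e$, and all derivatives of the other coordinates of $u(s)$ are $\lesssim1$.

\emph{Step 3: derivatives of all orders.} The curve $X(s)=(u(s),x(s))$ solves the square system $\mathcal G(X,s)=0$ consisting of
\[
e(u,s)=0,\qquad g(x)=0,\qquad x_j=\pi_jz^{a_j}(1+W_j(z))\quad(j>k).
\]
Its ordinary Jacobian determinant is the product of the Jacobian of $e$, of $J_0(x)$, and of powers of the arguments. Below, $K$ denotes a sufficiently large constant, and $q$ is a fixed integer with $q\epsilon\ge6K$. The choice of $K$ does not depend on $q$.

Fix $s$ and $n>q$. Consider jets at $s$, that is, elements of the Banach algebra $\R[\zeta]/(\zeta^{n+1})$ with the norm $\|\sum c_i\zeta^i\|=\sum|c_i|r^i$, where
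\[
0<r\le r_1=c\min(1/\mu_n,\rho).
\]
Let $T$ be the Taylor polynomial of $X$ at $s$ of degree $q$. By Step 2, $\|T_j-X_j(s)\|\lesssim r$ for every coordinate. For every argument $X_j$ this norm is at most $Cr$, and also $\lesssim rX_j(s)$. If $c$ and $s$ are small, Lemma~\ref{lem:est}(a) therefore gives
\begin{equation}\label{eq:jet}
\|f(T+\eta)\|\lesssim1\qquad\text{whenever }\eta(0)=0,\ \ \|\eta\|\le rz^K,
\end{equation}
uniformly in $n$ and $r$. Here $f$ is any of the finitely many elements of $\B_d$ and $\cR'[s]$ that we use. The same bound is clear for the functions $e^{-\alpha L}$, $\alpha\ge0$.

The jet $f(T)$ agrees with the jet of $f(X)$ up to order $q$. Its $(q+1)$-st derivative in $\zeta$ is a polynomial in three kinds of terms: the values at $T$ of derivatives of $f$ by $\theta_j$, $\partial_{y_i}$ and $\partial_s$; the quotients $T_j^{(i)}/T_j$ for the arguments; and the $T_j^{(i)}$ for the other coordinates. Each of these has norm $\lesssim1$. So the terms of $f(T)$ of order greater than $q$ have norm $\lesssim r^{q+1}$.

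This has two consequences. First, $\|\mathcal G(T)\|\lesssim r^{q+1}$. Second, by \eqref{eq:fixed} and the choice of $q$, each factor of the Jacobian determinant at $T$ differs in norm from its constant term by at most half the absolute value of that term. Hence $\|\partial_X\mathcal G(T)^{-1}\|\le z^{-K}$.

Now let $T+\eta$ be the jet of $X$. If $\|\eta\|\le rz^{3K}$, then Taylor's formula for $\mathcal G(T+\eta)=0$, together with \eqref{eq:jet}, gives
\[
\|\eta\|\le z^{-2K}\big(r^{q+1}+\|\eta\|^2\big)\le\tfrac12rz^{3K}.
\]
The quantity $\|\eta\|/r$ is continuous in $r$ and tends to $0$ with $r$. So $\|\eta\|\le rz^{3K}$ for all $r\le r_1$. By \eqref{eq:jet}, the jet of $G$ has norm at most $1/\rho$ for $r=r_1$. Thus $|G^{(i)}(s)|\le i!\,\rho^{-1}r_1^{-i}$ for $i\le n$. These are the remaining bounds required in Lemma~\ref{lem:flat}.
\end{proof}

\subsection{The induction}

\begin{lemma}\label{lem:step}
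Let $z$ be a positive infinitesimal, and let $x$ be a point with $d$ arguments and $l=0$. Then $\mathrm A(x,O_z)$ holds in each of the following cases.
\begin{itemize}
\item[\textup{(I)}] $z=\min_jx_j$, and Proposition~\ref{prop:main} holds for $d-1$ arguments.
\item[\textup{(II)}] $x$ is $O_z^-$-bounded, and $\mathrm A(x,O_z^-)$ holds.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\m$ be the maximal ideal of $O_z$, and take $\p,g,J,x'$ as in (C). Number the variables so that $J_0=\det(\theta_jg_i)_{i,j\le k}$. Note that the values at $x$ of the elements of $\B_d$ lie in $O_z^-$.

\emph{Step 1: the base point.} In case (I), let $z=x_{j_0}$, $a_j=v(x_j)$ and $c_j=x_j/z^{a_j}$. For each $j\ne j_0$ take $c_j$ if it is finite, and $1/c_j$ otherwise. This gives an $O_z^-$-bounded point with $d-1$ arguments, which is congruent to a tame $O_z^-$-exact point $x^-$. Let $\pi_j$ be the corresponding coordinate of $x^-$, or its reciprocal, and let $\pi_{j_0}=1$. Choose $E\subset O_z^-$ for $x^-$ as in Lemma~\ref{lem:ext}. Take $L\in E$ with $v(L+\log z)>0$, and replace $z$ by $e^{-L}$. This does not change $v$.

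In case (II), let $x^-$ be the point provided by $\mathrm A(x,O_z^-)$, and choose $E$ in the same way. Put $a=0$, $\pi=x^-$ and $L=-\log z$.

In both cases $x'$ has the form \eqref{eq:sub} for some $w'$ with $v(w')>0$, and the coefficients of all the series $\hat F$ take values in $E$. Choose $\delta$ as in Section~\ref{sec:van} with $2\delta<v(w')$, and an integer $\kappa>v(J(x'))$. Put $N=10(\kappa+2)$.

\emph{Step 2: moving to a finite sum.} Fix $n$ with $n\delta>N$. The point $w'$ belongs to the open set
\[
\Sigma=\big\{w:\ |w|<z^{2\delta},\ \ |g^{[n]}(z^a,w)|<z^N,\ \ |J^{[n]}(z^a,w)|>z^\kappa\big\}.
\]
This set is semialgebraic over the real closure $K_0$ of the field $E(z^\alpha:\alpha\in\R)$. Hence $w'$ is joined in $\Sigma$, by a semialgebraic path, to a point with coordinates in $K_0$. Moreover, $\Sigma$ contains a ball about that point whose radius is a power of $z$.

The field $\hat K=O_z/\m$ is complete with respect to $v$ \cite{LiRo}. The closure in $\hat K$ of the finite sums $\sum c_\alpha z^\alpha$, $c_\alpha\in E$, is the Levi-Civita field over $E$. This field is real closed, so it contains the image of $K_0$. We may therefore prolong the path in $\Sigma$ until it ends at a finite sum $W(z)=\sum_{\alpha\ge2\delta}W_\alpha z^\alpha$, with $W_\alpha\in E^d$.

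On $\Sigma$ we have $|g|\le2z^N$ and $|J|\ge z^\kappa/2$. Correct the path by Lemma~\ref{lem:newton}, with $B=z^{-\kappa-2}$. We obtain an internal path in $\ns Y(g,J)$ from $x'$ to a point $\tilde x$, on which $|w|\le z^\delta$ and $|J|\ge z^{\kappa+1}$.

\emph{Step 3: $F(\tilde x)\in\m$ for every $F\in\p$.} Let $\mathcal T$ be the Tate algebra over $\hat K$ of the polydisc $v(w)\ge\delta$. For $F\in\B_d$, the series $\hat F(z^a,w)$ belongs to $\mathcal T$. By Lemma~\ref{lem:est}(b), it computes $F$ modulo $\m$ on this polydisc. The ring $\mathcal T$ is regular and Noetherian \cite{BGR}. By the Jacobian criterion \cite[\S30]{Mat}, so is $\mathcal T[1/\hat J]/(\hat g)$, which is therefore a finite product of domains. Let $\chi$ be the idempotent of the factor that contains the point $w'$.

If $F\in\p$, then all its iterated derivatives by the fields $D_i$ lie in $\p$, and so vanish at $w'$ in $\hat K$. By Krull's intersection theorem, $\chi\hat F=0$.

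Write $\chi=H/\hat J^{\,i}$ with $H\in\mathcal T$. Choose a polynomial $H_1\in O_z[w]$ with $v(H-H_1)>i(\kappa+1)$ on the polydisc. Along our path, $H_1/J^i$ is an internal continuous function, infinitesimally close to the value of $\chi$. That value is always $0$ or $1$, and it is $1$ at the start. So $\chi=1$ along the whole path, and $F(\tilde x)\in\m$.

\emph{Step 4: passing to a good curve.} Form a point $u$ from $x^-$, the numbers $\pi_j$ for $j\in I$, the entries of the $W_\alpha$ and, in case (I), the number $L$. By Lemma~\ref{lem:ext}, it is tame and $O_z^-$-exact. The nonzero elements of $E$ have valuation zero and $W(z)\in\Sigma$, so \eqref{eq:hyp} holds at $u$. Choose a leaf $U$ of $u$, including the leading coefficient of $\hat J(Z^a,W)$ among the factors required not to vanish. In case (II), now append $L$ to $u$ and multiply $U$ by the $L$-axis; no coefficient depends on $L$ in this case.

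We are in the setting of Section~\ref{sec:van}. At $u$ the ratio $(\log R)/L$ is infinitesimal, and $\Phi(u)=\tilde x$. Let $F\in\p$. By Step 3 and \eqref{eq:asym}, all the coefficients of $\hat F(Z^a,\hat w(Z))$ vanish at $u$, since a first nonzero coefficient would have valuation zero. Hence they vanish on $U$.

There is a connected internal subset of $\ns\Omega$ that contains $u$ and meets the extension of a good curve in $\Omega$. In case (I), this follows from Lemma~\ref{lem:path}, since $u$ has $d-1$ arguments. In case (II), choose an internal path in the leaf to a standard point. First increase $L$ beyond the maximum of the gauge of the leaf on that path, and then follow the path. We arrive at a good curve of the form $L=1/s$.

Apply $\Phi$. The point $\tilde x$, and with it $x'$, lies in the same component of $\ns Y(g,J)$ as the image of the good curve. By Lemma~\ref{lem:van}, $\p$ vanishes on this image. This proves (C).
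\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use induction on $d$. The case $d=0$ follows from Lemma~\ref{lem:ext}. Let $x$ have $d$ arguments, and let $O_0$ be the smallest convex ring for which $x$ is bounded. Then $\mathrm A(x,O_0)$ holds: if no argument is infinitesimal, take the standard part of $x$, and otherwise use case (I) of Lemma~\ref{lem:step}.

The convex rings are linearly ordered by inclusion. Call $O\supset O_0$ \emph{settled} if $\mathrm A(x,O')$ holds whenever $O_0\subset O'\subset O$, and let $O_1$ be the union of the settled rings. We claim that $O_1$ is settled. Only $\mathrm A(x,O_1)$ needs proof, so take $\p,g,J,x'$ as in (C) for $O_1$. The number $1/J(x)$ belongs to some settled ring $O$. Let $x''$ be the point provided by $\mathrm A(x,O)$. Then $\p\subset\p(x'')$ and $J(x'')\ne0$. As $x''$ is tame, it lies in the extension of a connected standard subset of $Y(g,J)$ on which $\p$ vanishes. By (N), applied to $O$, the points $x'$ and $x''$ are joined in $\ns Y(g,J)$. This proves (C) and the claim.

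Let $x'$ be the point provided by $\mathrm A(x,O_1)$. Suppose that $z=|x-x'|\neq0$. Then $x'$ also serves for every ring between $O_1$ and $O_z^-$. By case (II) of Lemma~\ref{lem:step}, the ring $O_z\supsetneq O_1$ is settled, a contradiction. So $x'=x$, and this point serves for every $O\supset O_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\mathcal A_n$ be the algebra of smooth functions on $\R^n$ of the form
\[
\xi\mapsto f\Big(\frac1{1+\xi_1^2},\dots,\frac1{1+\xi_n^2},\,\xi\Big),\qquad f\in\B_n[y_1,\dots,y_n].
\]
It is stable under differentiation. The structure generated by all the $\mathcal A_n$ defines each $F\in\B_d$ on $(0,1]^d$ and hence, by rescaling, on every $(0,b]^d$. By Lemma~\ref{lem:ops}(a) and \eqref{eq:glob}, it contains $\R_M$. So it defines all $M$-constructible functions, and it suffices to prove that it is o-minimal.

A square system in $\mathcal A_n$ has finitely many regular solutions. Otherwise a sequence of distinct ones would give a nonstandard regular solution of the system $f(x,y)=0$, $x_j(1+y_j^2)=1$. By Proposition~\ref{prop:main}, this point would lie in the extension of a connected standard set of regular solutions. Such a set is a single point, a contradiction.

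Next, if the system depends on parameters $t\in\R^p$, with equations in $\mathcal A_{p+n}$, then the number of regular solutions is bounded in $t$. This is Lion's principle \cite{Lion}; we include a proof by induction on $p$. Add an unknown equal to the reciprocal of the Jacobian, so that all solutions become regular. Suppose that there are at least $i$ solutions for $t=t^{(i)}$. Letting the last parameter $t_p$ vary gives a closed one-dimensional submanifold $\Gamma_i$ on which $t_p$ has no critical points. So $\Gamma_i$ has at least $i$ components. By Sard's theorem, there is a point such that the squared distance to it is a Morse function on every $\Gamma_i$. Its minima on the components are regular solutions of one square system with $p-1$ parameters. This contradicts the induction hypothesis.

Now let $f\in\mathcal A_{p+n}$, and suppose that $\{\xi:f(t,\xi)=0\}$ has at least $i$ components. For small $\varepsilon>0$ and a generic small $c\in\R^n$, the function $f^2+\varepsilon|\xi-c|^2$ has at least $i$ nondegenerate local minima. These are regular solutions of a square system with parameters $(t,\varepsilon,c)$. Hence the number of components is bounded in $t$.

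Every quantifier-free definable set of our structure is a projection of the zero set of a function in some $\mathcal A_n$. So its intersections with affine subspaces have a uniformly bounded number of connected components. By Wilkie's theorem of the complement \cite[Theorem~1.9]{W99}, an expansion of the real field by total $C^\infty$ functions with this property is o-minimal.
\end{proof}

\end{document}
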